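\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\mz{{\mathbb{Z}}}
\def\mq{{\mathbb{Q}}}
\def\mr{{\mathbb{R}}}
\def\mc{{\mathbb{C}}}
\def\ee{{\mathbf{e}}}
\def\cD{{\mathcal{D}}}
\def\cP{{\mathcal{P}}}
\def\cT{{\mathcal{T}}}
\def\cV{{\mathcal{V}}}
\def\re{\operatorname{Re}}

\begin{document}

\title{On the differential transcendence of lacunary series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jacobi found an algebraic differential equation for $\sum q^{n^2}$, and it is an old question whether $\sum q^{n^3}$ satisfies one. We show that it does not. More generally, if $u_n=an^c+o(n^{c-1})$ with $a>0$, $c>1$, $c\neq 2$, and $w_n\sim n^b$, then $\sum w_nq^{u_n}$ satisfies no algebraic differential equation. Among the series with polynomial exponents and polynomial coefficients we determine the differentially algebraic ones, and we find all algebraic relations in each degree greater than two.
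\end{abstract}

\maketitle

\section{Introduction}

This paper studies power series with gaps from the point of view of differential algebra. A function is \emph{differentially algebraic} if it satisfies a nontrivial polynomial relation with its derivatives, and \emph{differentially transcendental} otherwise. Very large gaps force differential transcendence, but moderate gaps need not, since Jacobi \cite{Ja48} showed that $\sum q^{n^2}$ satisfies an equation of order three.\par\smallskip

The closest earlier result known to us is the gap theorem of L. Lipshitz and L. Rubel \cite{LR86}. It covers series with Hadamard gaps, but does not reach exponents of polynomial growth. The first case left open is whether $\sum q^{n^3}$ is differentially algebraic. This question is recorded in \cite[Exercise 6.63]{St99} and in \cite{Pa18}, and to our knowledge it has not been answered.\par\smallskip

Our main result, Theorem \ref{thm:gap}, answers it. It shows that the squares are the only exception among sufficiently regular sequences of exponents.

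\begin{theorem}
Let $c>1$, $c\ne2$, $a>0$, $b\in\mr$, $\beta\in\mq$, and let $\chi:\mz\to\mc$ be periodic and not identically zero. If the real numbers $u_n$ and the complex numbers $w_n$ satisfy
$$u_n=a(n+\beta)^c+o(n^{c-1}),\qquad w_n=(\chi(n)+o(1))\,n^b,$$
then $\sum w_nq^{u_n}$ is differentially transcendental.
\end{theorem}

This applies to $\sum q^{P(n)}$ for every $P\in\mq[x]$ of degree at least three with positive leading coefficient, and to $\sum q^{\lfloor n^c\rfloor}$ for every real $c>1$ other than $2$. The geometric series and Jacobi's series show that $c=1$ and $c=2$ must be excluded.\par\smallskip

For polynomial exponents we can say more. Let $\cV_k$ be the $\mc(q)$-span of $1$ and the series $\sum_{n\ge0}n^jq^{P(n)}$, where $j\geq 0$ is an integer and $P\in\mz[x]$ has degree $k$ and positive leading coefficient. Periodic coefficients and integer-valued $P$ give nothing new, as one can split the sum into arithmetic progressions. Let $\cT\subseteq\cV_2$ be the $\mc(q)$-span of $1$ and the theta series $\sum_{n\in\mz}n^jq^{P(n)}$ with $P$ quadratic. The following is proved as Theorem \ref{thm:poly}.

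\begin{theorem}
An element of $\cV_2+\cV_3+\cdots$ is differentially algebraic if and only if it lies in $\cT$. For $k\ge3$, elements of $\cV_k$ that are linearly independent in the $\mc(q)$-vector space $\cV_k/\mc(q)$ are algebraically independent over the field of all differentially algebraic functions.
\end{theorem}

One step of the method parallels an idea that D. Jo\'o and K. Mincheva \cite{JM15} used to compute the dimension of polynomial semirings. In a totally ordered idempotent semiring a sum equals its dominant term. A relation therefore reduces to a tie between two monomials, and this limits what each variable can add to the dimension. The analogous step here is Proposition \ref{prop:tie}: an algebraic relation between Dirichlet series forces ties, and the ties limit the dimension of the $\mq$-span of the exponents.\par\smallskip

Applied directly to a power series this says nothing, because the exponents are integers. The second ingredient, Proposition \ref{prop:limit}, changes the exponents. When $q$ approaches $1$ along a suitable curve tangent to the unit circle, the rescaled derivatives of our series converge to Dirichlet series with exponents proportional to $m^{c/(c-1)}$. Algebraic dependence survives the limit. For the cubes the new exponents are the numbers $m^{3/2}$, whose $\mq$-span has infinite dimension. For the squares they are squares again.\par\smallskip

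In Section \ref{sec:prelim} we fix notation and give the arguments with dominant terms. The gap theorem is proved in Section \ref{sec:gap}, and Section \ref{sec:poly} treats polynomial exponents.

\section{Preliminaries}\label{sec:prelim}

We write $\ee(x)=e^{2\pi ix}$ and $q^u=e^{-ut}$, and regard our series as functions on the half-plane $\re t>0$. The meromorphic functions there form a field with the derivation $\partial=-d/dt=q\,d/dq$. We denote by $\cD$ the set of those $F$ for which $F,\partial F,\partial^2F,\dots$ are algebraically dependent over $\mc$. Functions are \emph{differentially independent} over a field if they and all their derivatives are algebraically independent over it.

Parts (i) and (ii) below follow from the additivity of differential transcendence degree \cite[Chapter II]{Ko73}. Part (iii) holds because the series in it are derivatives of modular forms of weight $1/2$ or $3/2$, up to constant factors; see \cite[Section 2]{Sh73} and \cite[Section 5]{Za08}.

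\begin{proposition}\label{prop:diff}
$\ $
\begin{itemize}
\item[(i)] $\cD$ is a differential field containing every $q^u$. A function satisfying a nontrivial algebraic differential equation with coefficients in $\cD$ belongs to $\cD$.
\item[(ii)] If $\partial^hF_1,\dots,\partial^hF_r$ are differentially independent over $\mc$ for some $h\ge0$, then $F_1,\dots,F_r$ are differentially independent over $\cD$.
\item[(iii)] For periodic $\chi$, rational $a>0$ and an integer $j\ge0$ we have $\sum_{n\in\mz}\chi(n)n^jq^{an^2}\in\cD$. In particular $\cT\subseteq\cD$.
\end{itemize}
\end{proposition}

We will also need three classical theorems. Recall that a holomorphic function $H$ on a sector with vertex $0$ has the \emph{Gevrey expansion} $\sum h_mt^m$ if on each closed subsector $|H(t)-\sum_{m<n}h_mt^m|\le C^{n+1}n!\,|t|^n$ for some $C$, all $n$ and all small $t$. Sectors may lie on the Riemann surface of the logarithm.

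\begin{proposition}\label{prop:classical}
$\ $
\begin{itemize}
\item[(i)] (Besicovitch, \cite{Be40}) For fixed $d\geq 2$ the numbers $f^{1/d}$, where $f$ runs over the positive integers free of $d$-th powers, are linearly independent over $\mq$.
\item[(ii)] (Six exponentials theorem, \cite[Chapter II]{La66}) If $\gamma\notin\mq$ and $p_1,p_2,p_3$ are distinct primes, then some $p_i^\gamma$ is transcendental.
\item[(iii)] (Watson, see \cite[Chapter 4]{Ba00}) The functions with a Gevrey expansion on a given sector form an algebra. If the opening exceeds $\pi$, then taking the expansion is an injective homomorphism to $\mc[[t]]$.
\end{itemize}
\end{proposition}

The \emph{rank} of a set of real numbers is the dimension of its $\mq$-span.

\begin{lemma}\label{lem:rank}
If $\xi_0>0$ is rational and $\gamma\in\mr\setminus\mz$, then $\{(\xi_0+n)^\gamma : n\in\mz,\ n\ge0\}$ has infinite rank.
\end{lemma}
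\begin{proof}
Let $M$ be the denominator of $\xi_0$. The set contains $\xi_0^\gamma m^\gamma$ for all positive $m\equiv1 \pmod M$. If the rank is finite, these $m^\gamma$ span a finite dimensional $\mq$-subalgebra of $\mr$, that is, a number field $L$. Thus $p^\gamma\in L$ for infinitely many primes $p$. By (ii) of Proposition \ref{prop:classical}, $\gamma$ is rational. Since it is not an integer, all these primes ramify in $L$, which is impossible.
\end{proof}

Our first use of dominant terms is to pass a relation to a limit.

\begin{lemma}\label{lem:leading}
Let $F_1,\dots,F_r$ and $G_1,\dots,G_r$ be holomorphic on the half-plane. Suppose that there are real numbers $m_i$, a disc $\Delta$ in the half-plane and maps $t_N$ from $\Delta$ to the half-plane such that $N^{-m_i}F_i(t_N(s))\to G_i(s)$ for $s\in\Delta$, along a sequence $N\to\infty$. If the $F_i$ are algebraically dependent over $\mc$, then so are the $G_i$.
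\end{lemma}
\begin{proof}
Let $R(F_1,\dots,F_r)=0$ with $R\ne0$. Give the $i$-th variable weight $m_i$, and let $R_0$ be the sum of the terms of $R$ of the largest weight $m$. Dividing the relation at $t_N(s)$ by $N^m$ and taking the limit gives $R_0(G_1,\dots,G_r)=0$ on $\Delta$, hence everywhere.
\end{proof}

By a \emph{Dirichlet series} we mean a sum $\sum_{\lambda\in\Lambda}g_\lambda e^{-\lambda s}$, absolutely convergent for $\re s>0$, where $\Lambda\subset[0,\infty)$ has finitely many elements in each bounded interval. Its \emph{support} is the set of $\lambda$ with $g_\lambda\neq0$, and its \emph{order} is the least element of the support. The coefficients are determined by the function, so identities between Dirichlet series also hold in the ring of formal sums of this shape. The order takes values in the totally ordered idempotent semiring $([0,\infty],\min,+)$. A sum of nonzero series can vanish only if the least order occurs at least twice.

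\begin{proposition}\label{prop:tie}
Let $G=\sum_{\lambda\in\Lambda}g_\lambda e^{-\lambda s}$, with $g_\lambda\in\mc^r$, be a vector of Dirichlet series that are algebraically dependent over $\mc$. Then there are a proper subspace $W\subset\mc^r$ and $\mu\ge0$ with the following property. Each element $\lambda$ of $S=\{\lambda: g_\lambda\notin W\}$ lies in the $\mq$-span of the other elements of $S\cap[0,\lambda+\mu]$.
\end{proposition}
\begin{proof}
Choose $0\ne R\in\mc[Y_1,\dots,Y_r]$ of least degree with $R(G)=0$. For $w\in\mc^r$ set
$$\phi(w)=\sum_i w_i\frac{\partial R}{\partial Y_i}(G).$$
By minimality $\phi\ne0$, so $W=\ker\phi$ is proper. Series of distinct orders are linearly independent, so the nonzero values of $\phi$ have only finitely many orders. Let $\mu$ be the largest.

Suppose that the property fails for $\lambda_0\in S$. Then there is a $\mq$-linear map $\ell:\mr\to\mq$ with $\ell(\lambda_0)=1$ which vanishes on the other elements of $S\cap[0,\lambda_0+\mu]$. The rule $e^{-\lambda s}\mapsto\ell(\lambda)e^{-\lambda s}$ defines a $\mc$-linear derivation of the ring of formal sums. Applying it to $R(G)=0$ gives
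$$\sum_{\lambda\in S}\ell(\lambda)\phi(g_\lambda)e^{-\lambda s}=0.$$
The term with $\lambda=\lambda_0$ has order at most $\lambda_0+\mu$. Every other nonzero term has order greater than $\lambda_0+\mu$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:rank}
Assume that $\Lambda$ satisfies one of the following conditions.
\begin{itemize}
\item[(a)] The differences of consecutive elements tend to infinity.
\item[(b)] For some integer $d\ge2$ the numbers $\lambda^d$, $\lambda\in\Lambda$, are rational with a common denominator.
\end{itemize}
If Dirichlet series supported in $\Lambda$ are algebraically dependent over $\mc$, then some nontrivial $\mc$-linear combination of them has support of finite rank. In particular, a differentially algebraic Dirichlet series supported in $\Lambda$ has support of finite rank.
\end{corollary}
\begin{proof}
A nonzero linear form vanishing on $W$ gives a combination supported in $S$, so it suffices to show that $S$ has finite rank. In case (a), every large $\lambda\in S$ lies in the span of the smaller elements of $S$, and the claim follows.

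In case (b), rescale $s$ so that every $\lambda^d$ is an integer. Each $\lambda>0$ is then uniquely $mf^{1/d}$, with $m$ a positive integer and $f$ free of $d$-th powers. Let $\lambda$ be the least element of $S$ with a given $f$. By Proposition \ref{prop:tie} and (i) of Proposition \ref{prop:classical}, another element with the same $f$ lies in $(\lambda,\lambda+\mu]$. Hence $f^{1/d}\le\mu$, and only finitely many $f$ occur in $S$.

For the last statement, apply the first to the derivatives of the series. A nontrivial combination of them multiplies $g_\lambda$ by a nonzero polynomial in $\lambda$, which removes only finitely many points from the support.
\end{proof}

\begin{remark}{\rm
The last statement of Corollary \ref{cor:rank} is a case of a theorem of A. Ostrowski \cite{Os20}, whose proof also compares leading terms. We need the version for several series in Section \ref{sec:poly}. The counterpart of Proposition \ref{prop:tie} in \cite{JM15} is Lemma 3.5, where a tie between two monomials expresses a power of the new variable through the coefficients. Here a tie expresses a new exponent through the others.}
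\end{remark}

\section{Differential transcendence of series with regular gaps}\label{sec:gap}

Throughout this section $c>1$ is fixed, $\gamma=c/(c-1)$, and
\begin{equation}\label{eq:window}
t_N(s)=sN^{-c}-2\pi iN^{1-c}\qquad(N>0,\ \re s>0).
\end{equation}
We also fix a disc $\Delta$ whose closure lies in the half-plane. For $\chi$ of period $M$ put
$$\hat\chi(\xi)=\frac1M\sum_{n=1}^M\chi(n)\ee(n\xi)\quad\text{if }\xi\in M^{-1}\mz,$$
and $\hat\chi(\xi)=0$ for other real $\xi$. This function does not depend on the choice of $M$, has period $1$ and determines $\chi$.

\begin{definition}{\rm
A series $F=\sum_{n\ge n_0}w_nq^{u_n}$ with real exponents is \emph{regular of type $c$} with \emph{data} $(a,\beta,b,\chi)$ if $a>0$, $\beta\in\mq$, $b\in\mr$, $\chi$ is periodic, and
$$u_n=a(n+\beta)^c+o(n^{c-1}),\qquad w_n=(\chi(n)+o(1))n^b.$$
Its \emph{dual} is the Dirichlet series
$$G(s)=\frac{\ee(1/8)}{\sqrt{ac(c-1)}}\sum_{\xi>0}\hat\chi(\xi)\ee(\beta\xi)\,v_\xi^{\,b+1-c/2}\,e^{-\lambda_\xi s},$$
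where $v_\xi=(\xi/(ac))^{1/(c-1)}$ and $\lambda_\xi=av_\xi^c$.}
\end{definition}

Note that $\lambda_\xi$ is a constant multiple of $\xi^\gamma$. Also, $\partial^hF$ is regular with data $(a,\beta,b+ch,a^h\chi)$, and its dual is $(-d/ds)^hG$.

We first treat the series without error terms. Put $x_n=n+\beta$ and
$$F^0(t)=\sum_{x_n>0}\chi(n)x_n^be^{-atx_n^c}.$$

\begin{lemma}\label{lem:exact}
If $b\ge2c$ and $\re s>0$, then as $N\to\infty$,
$$N^{-b-1/2}F^0(t_N(s))=G\big(s+2\pi i(c-1)N\big)+o(1).$$
\end{lemma}
\begin{proof}
Let $g(v)=v^be^{-asv^c}$ for $v>0$ and $g(v)=0$ otherwise. This is a $C^2$ function which decays rapidly together with its derivatives. Poisson summation gives
$$N^{-b-1/2}F^0(t_N(s))=\sum_{\xi\in M^{-1}\mz}\hat\chi(\xi)\ee(\beta\xi)N^{1/2}I(g,\xi),$$
where
$$I(g,\xi)=\int_0^\infty g(v)\,\ee\big(N(av^c-\xi v)\big)\,dv.$$
Choose a smooth $\varphi\ge0$ supported in $[1/2,2]$ with $\sum_U\varphi(v/U)=1$ for $v>0$, where $U$ runs over the integer powers of $2$. Put $g_U(v)=g(v)\varphi(v/U)$. With $T=NU^c$ and $\eta=\xi U^{1-c}$ we have
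$$I(g_U,\xi)=U\int_{1/2}^2 g(Uv)\varphi(v)\,\ee\big(T(av^c-\eta v)\big)\,dv.$$
The amplitude $g(Uv)\varphi(v)$ has $C^2$ norm $O(U^be^{-\delta U^c})$ for some $\delta>0$.

There is a compact interval $J\subset(0,\infty)$ such that $|acv^{c-1}-\eta|\gg1+|\eta|$ for $\eta\notin J$ and $v\in[1/2,2]$. For these $\eta$, two integrations by parts bound the integral by a constant times the norm of the amplitude times
$$\big(T(1+|\eta|)\big)^{-2}\le N^{-2}(U^{-2c}+U^{-2})(1+|\xi|)^{-2}.$$
There are $O(U^{c-1})$ values of $\xi$ with $\eta\in J$. For them van der Corput's second derivative test \cite[Chapter VIII]{St93} gives the factor $T^{-1/2}$ instead. Hence
\begin{equation}\label{eq:dom}
\sum_\xi N^{1/2}|I(g_U,\xi)|\ll U^{b+1}e^{-\delta U^c}\Big(U^{c/2-1}+N^{-3/2}(U^{-2c}+U^{-2})\Big).
\end{equation}
As $b\ge2c$, the right side has a bound independent of $N\ge1$ that is summable over $U$.

Now fix $U$. The terms with $\eta\notin J$ contribute $o(1)$ in total, and those among them with $\xi>0$ have $g_U(v_\xi)=0$. For each of the finitely many other $\xi$, the phase $av^c-\xi v$ has the single critical point $v_\xi$, with critical value $-(c-1)\lambda_\xi$. The stationary phase formula \cite[Chapter VIII]{St93} gives
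$$N^{1/2}I(g_U,\xi)=\frac{\ee(1/8)\,g_U(v_\xi)}{\sqrt{ac(c-1)v_\xi^{c-2}}}\,\ee\big(-(c-1)N\lambda_\xi\big)+o(1).$$
The main terms are absolutely summable over $U$ and $\xi$, uniformly in $N$. Summing, and using (\ref{eq:dom}) for dominated convergence, we obtain the claim.
\end{proof}

The error terms in $u_n$ and $w_n$ are too large to be estimated term by term. They are, however, negligible on average over $N$.

\begin{lemma}\label{lem:perturb}
Let $F_1,\dots,F_r$ be regular of type $c$, with parameters $b_i\ge2c$. Then there is a sequence $N\to\infty$ along which $N^{-b_i-1/2}(F_i-F_i^0)(t_N(s))\to0$ for all $i$ and all $s\in\Delta$.
\end{lemma}
\begin{proof}
Consider one of the series and drop the index. Finitely many terms contribute $O(1)$, so we may assume that $F$ and $F^0$ are both summed over $n\ge n_0$ with $n_0$ large. Let $X\ge1$ and put $N=Xy^{-1/(c-1)}$ for $y\in[1,2]$. Then
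$$t=t_N(s)=sX^{-c}y^\gamma-2\pi iX^{1-c}y.$$
With $d_n=u_n-ax_n^c$ and $\nu_n=ax_n^cX^{1-c}$ we can write $(F-F^0)(t)=\sum_n f_n(y)\ee(\nu_ny)$, where
$$f_n(y)=e^{-as(x_n/X)^cy^\gamma}\big(w_ne^{-td_n}-\chi(n)x_n^b\big).$$

Let $\|\cdot\|$ be a Banach algebra norm on $C^2[1,2]$. We have $\|td_n\|=o(1)(n/X)^{c-1}$ and $w_n-\chi(n)x_n^b=o(n^b)$ as $n\to\infty$, uniformly in $X$ and $s\in\Delta$. We use the inequality $\|e^z-1\|\le\|z\|e^{\|z\|}$. The first factor of $f_n$ absorbs positive powers of $n/X$ and $\exp(O((n/X)^{c-1}))$. Thus
$$\|f_n\|\le\varepsilon_nn^be^{-\delta(n/X)^c},$$
where $\delta>0$ and $\varepsilon_n\to0$ are independent of $X$ and $s\in\Delta$.

Fix a smooth $\varphi\ge0$ with integral $1$ and compact support in $(1,2)$. Expanding the square and integrating by parts twice gives
$$\int\varphi(y)\Big|\sum_nf_n(y)\ee(\nu_ny)\Big|^2dy\ll\sum_{n,m}\frac{\|f_n\|\|f_m\|}{(1+|\nu_n-\nu_m|)^2}\le\sum_{n,m}\frac{\|f_n\|^2}{(1+|\nu_n-\nu_m|)^2}.$$
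Since $|\nu_n-\nu_m|\ge a(x_n/X)^{c-1}|n-m|$, the last sum is
$$\ll\sum_n\varepsilon_n^2n^{2b}e^{-2\delta(n/X)^c}\big(1+(X/n)^{c-1}\big)=o(X^{2b+1}).$$

Divide by $X^{2b+1}$, integrate over $s\in\Delta$, and add the results for the $r$ series. As $N\asymp X$, we can choose $y=y(X)$ so that all the functions in the statement tend to $0$ in $L^2(\Delta)$ when $X\to\infty$. They are holomorphic in $s$, so they also tend to $0$ pointwise.
\end{proof}

By a \emph{character} we mean a homomorphism $\omega$ from $(\mr,+)$ to the unit circle, not necessarily continuous. For $G=\sum g_\lambda e^{-\lambda s}$ we put $G^\omega=\sum\omega(\lambda)g_\lambda e^{-\lambda s}$. It has the same support as $G$.

\begin{proposition}\label{prop:limit}
Let $F_1,\dots,F_r$ be regular of type $c$, with parameters $b_i\ge2c$ and duals $G_i$. Then there are a character $\omega$ and a sequence $N\to\infty$ along which
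$$N^{-b_i-1/2}F_i(t_N(s))\to G_i^\omega(s)\qquad(1\le i\le r,\ s\in\Delta).$$
\end{proposition}
\begin{proof}
The supports of the $G_i$ generate a countable group. Take the sequence of Lemma \ref{lem:perturb}, and pass to a subsequence along which $\ee(-(c-1)N\lambda)$ converges for every $\lambda$ in this group. The limit is a homomorphism to the circle. It extends to a character $\omega$ because the circle is divisible. Now apply Lemma \ref{lem:exact} and dominated convergence.
\end{proof}

\begin{remark}{\rm
Lemma \ref{lem:exact} is a smooth form of van der Corput's $B$-process \cite{GK91}, where the exchange of $c$ and $c/(c-1)$ is classical. The averaging in Lemma \ref{lem:perturb} is a variant of the mean value theorem for exponential sums \cite{MV74}.}
\end{remark}

We can now prove the gap theorem.

\begin{theorem}\label{thm:gap}
A regular series of type $c\ne2$ with $\chi\ne0$ is differentially transcendental. In particular this holds for $\sum q^{n^3}$.
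\end{theorem}
\begin{proof}
Suppose that the series $F$ lies in $\cD$, and let $G$ be its dual. Choose an integer $h_0\ge 0$ with $b+ch_0\ge2c$. Since $\partial^{h_0}F\in\cD$, finitely many of the $\partial^hF$ with $h\ge h_0$ are algebraically dependent over $\mc$. By Proposition \ref{prop:limit} and Lemma \ref{lem:leading}, $G^\omega$ is differentially algebraic for some character $\omega$. Its exponents have the form $a'm^\gamma$, with $a'>0$ fixed and $m=M\xi$ a positive integer.

First assume that $\gamma\notin\mz$. This includes every $c>2$. Condition (a) of Corollary \ref{cor:rank} holds since $\gamma>1$, so the support of $G$ has finite rank. But $\hat\chi(\xi_0)\ne0$ for some rational $\xi_0>0$, and then the support contains $\lambda_{\xi_0+n}$ for all integers $n\ge0$. This contradicts Lemma \ref{lem:rank}.

Now let $\gamma\in\mz$, so that $\gamma\ge3$. Then $\omega(a'm^\gamma)=\omega(a')^{m^\gamma}$, so $G^\omega$ is a vertical translate of $G$. Hence $G$ is differentially algebraic. However, $G$ is itself regular of type $\gamma$, and its periodic factor is a nonzero multiple of $\hat\chi(m/M)\ee(\beta m/M)$. This contradicts the first case.
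\end{proof}

\section{Relations among series with polynomial exponents}\label{sec:poly}

We start by removing the obvious linear relations. Fix $k\ge2$. Call $P\in\mq[x]$ of degree $k$ \emph{reduced} if its leading coefficient $a_P$ is positive and its coefficients of $x^{k-1}$ and $x^0$ vanish. Call a finite set $\cP$ of reduced polynomials \emph{separated} if $a_P=a_{P'}$ whenever $a_P/a_{P'}$ is a $k$-th power in $\mq$. For periodic $\chi$ put
$$B(P,\chi,j)=\sum_{n\ge1}\chi(n)n^jq^{P(n)}.$$

Let $A$ be the $\mc$-span of the $q^\rho$ with $\rho\in\mq$, and let $E\subset\cD$ be its field of fractions. The functions $q^{l/M}$, $0\le l<M$, are linearly independent over the field of $2\pi i$-periodic functions. Hence that field and $E$ are linearly disjoint over $\mc(q)$.

\begin{lemma}\label{lem:normal}
Given finitely many series $\sum_{n\ge0}n^{j_i}q^{P_i(n)}$ as in the definition of $\cV_k$, there are a separated set $\cP$ and $M\ge1$ such that each of them is an $A$-linear combination of $1$ and series $B(P,\chi,j)$ with $P\in\cP$ and $\chi$ of period $M$.
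\end{lemma}
\begin{proof}
Write $P_i(x)=P_i^*(x+\beta_i)+\rho_i$ with $P_i^*$ reduced and $\beta_i,\rho_i\in\mq$. Choose positive rationals $m_i$ for which the polynomials $P_i^*(x/m_i)$ form a separated set. After multiplying all $m_i$ by a common integer, we may assume that $m_i$ and $m_i\beta_i$ are integers. Now use $m_i(n+\beta_i)$ as the index of summation. Up to finitely many terms it runs over the positive integers in a residue class modulo $m_i$.
\end{proof}

For the rest of the section $\cP$ is a separated set and $\chi_1,\dots,\chi_M$ is a basis of the functions of period $M$. We choose each $\chi_l$ to be even or odd.

For a regular series of type $k$ with $a=a_P$, the exponents of the dual satisfy
\begin{equation}\label{eq:exponents}
\lambda_\xi^{k-1}=\frac{\xi^k}{ak^k}.
\end{equation}
As $\cP$ is separated, $\lambda_\xi$ determines both $a$ and $\xi$. If $k\ge3$, the exponents of finitely many such duals satisfy condition (b) of Corollary \ref{cor:rank}.

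The dual does not see the lower coefficients of $P$. To recover them we move to another point of the unit circle. Replacing $t$ by $t-2\pi i\alpha$, with $\alpha\in\mq$, turns $B(P,\chi_l,j)$ into $B(P,\psi_{P,l},j)$, where
$$\psi_{P,l}(n)=\chi_l(n)\ee(\alpha P(n))$$
is again periodic.

\begin{lemma}\label{lem:twist}
For all $\alpha$ in some open interval the functions $\psi_{P,l}$, with $P\in\cP$ and $1\le l\le M$, are linearly independent.
\end{lemma}
\begin{proof}
For this statement we may replace the $\chi_l$ by the indicator functions of the residue classes. Let $\alpha$ be irrational. For $P\ne P'$ the polynomial $P-P'$ is not constant. By Weyl's equidistribution theorem $\ee(\alpha(P-P')(n))$ has mean value $0$ on every residue class. So the $\psi_{P,l}$ are orthogonal in mean, with nonzero norms, and hence independent. Independence is witnessed by a nonzero determinant of finitely many values, and this determinant is continuous in $\alpha$.
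\end{proof}

\begin{proposition}\label{prop:indep}
If $k\ge3$, the series $B(P,\chi_l,j)$ with $P\in\cP$, $1\le l\le M$ and $j\ge0$ are algebraically independent over $\cD$.
\end{proposition}
\begin{proof}
The derivation $\partial$ multiplies the $n$-th term by $P(n)$. The polynomials $x^jP^h$ with $0\le j<k$ and $h\ge0$ form a basis of $\mq[x]$. So the claim is equivalent to the differential independence over $\cD$ of the series with $j<k$. Since $x^{2k}$ divides $P^{2k}$, by (ii) of Proposition \ref{prop:diff} it suffices to show that the series with $j\ge2k$ are algebraically independent over $\mc$.

Suppose that finitely many of them are dependent. Choose a rational $\alpha$ as in Lemma \ref{lem:twist}. The corresponding series $B(P,\psi_{P,l},j)$ are dependent too, and they are regular of type $k$ with data $(a_P,0,j,\psi_{P,l})$. By Proposition \ref{prop:limit}, Lemma \ref{lem:leading} and Corollary \ref{cor:rank}, a linear combination of their duals has support of finite rank, with coefficients $z_{P,l,j}\in\mc$ not all zero.

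Choose $a$ such that $z_{P,l,j}\ne0$ for some triple with $a_P=a$, and put
$$\psi_j=\sum_{P:\,a_P=a}\ \sum_lz_{P,l,j}\psi_{P,l}.$$
By Lemma \ref{lem:twist} some $\psi_j$ is nonzero, so $\hat\psi_j(\xi_0)\ne0$ for some $j$ and some rational $\xi_0>0$. By (\ref{eq:exponents}), the coefficient of our combination at the exponent belonging to $(a,\xi)$ is a nonzero multiple of $\sum_j\hat\psi_j(\xi)v_\xi^j$. For $\xi\in\xi_0+\mz$ this is a fixed nonzero polynomial in $v_\xi$, so it is nonzero for all large such $\xi$. This contradicts Lemma \ref{lem:rank}, as $k/(k-1)\notin\mz$.
\end{proof}

Next we show that adding series of lower degree cannot produce a differential equation. The reason is that they vary slowly on the scale (\ref{eq:window}).

\begin{lemma}\label{lem:slow}
Let $Q\in\mr[x]$ have degree $d$ with $1\le d<k$ and positive leading coefficient. Let $\chi$ be periodic, and define $t_N$ by (\ref{eq:window}) with $c=k$. Then for $t=t_N(s)$ with $s$ fixed,
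$$\sum_{n\ge0}\chi(n)n^je^{-tQ(n)}=O\big(N^{(k-1)(j+1)/d}\big).$$
\end{lemma}
\begin{proof}
Splitting the sum into progressions, we may assume that $\chi=1$. Put $g(x)=x^je^{-tQ(x)}$. For each $m\geq 1$ the Euler--Maclaurin formula shows that the sum equals
$$\int_0^\infty g(x)\,dx+O\Big(1+\int_0^\infty|g^{(m)}(x)|\,dx\Big).$$
We have $|t|\asymp N^{1-k}$ and $\re t\asymp N^{-k}$. Rotating the path to the ray $\arg x=-(\arg t)/d$ shows that the first integral is $O(|t|^{-(j+1)/d})$.

The function $g^{(m)}$ is a linear combination of terms $t^px^le^{-tQ(x)}$ with $0\le p\le m$ and $0\le l\le j+dp-m$. The integral of the absolute value of such a term is $O(N^\kappa)$, where
$$\kappa=(1-k)p+\frac{k(l+1)}d\le m+\frac{k(j+1-m)}d.$$
Since $k>d$, this is negative for large $m$.
\end{proof}

\begin{proposition}\label{prop:mixed}
If $k\ge3$, $F_k\in\cV_k\setminus\mc(q)$ and $L\in\cV_2+\dots+\cV_{k-1}$, then $F_k+L\notin\cD$.
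\end{proposition}
\begin{proof}
After multiplying by a polynomial in $q$, we may assume that $F_k$ and $L$ are $\mc[q]$-linear combinations of the spanning series. By Lemma \ref{lem:normal},
$$F_k=f_0+\sum f_{P,l,j}B(P,\chi_l,j),\qquad f_0,f_{P,l,j}\in A.$$
Some $f_{P,l,j}$ is nonzero, since $F_k\notin\mc(q)$. Let $j_0$ be the largest $j$ for which this happens. The elements of $A$ are entire functions of $t$. So we can choose a rational $\alpha$ as in Lemma \ref{lem:twist} such that no nonzero $f_{P,l,j_0}$ vanishes at $t=-2\pi i\alpha$. Then the periodic functions
$$\psi_a=\sum_{P:\,a_P=a}\ \sum_lf_{P,l,j_0}(-2\pi i\alpha)\,\psi_{P,l}$$
are not all zero. Let $G$ be the sum over $a$ of the duals with data $(a,0,j_0,\psi_a)$. By (\ref{eq:exponents}) and Lemma \ref{lem:rank} its support has infinite rank.

Put $F(t)=(F_k+L)(t-2\pi i\alpha)$ and consider $N^{-j_0-kh-1/2}(\partial^hF)(t_N(s))$. By Lemma \ref{lem:slow}, $L$ and $f_0$ contribute $O(N^{C-h})$, where $C$ does not depend on $h$. This tends to $0$ once $h$ is large. The rest of $\partial^hF$ is a finite linear combination of series
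$$\sum_{n\ge1}\psi_{P,l}(n)n^j(P(n)+\rho)^hq^{P(n)+\rho}\qquad(j\le j_0,\ \rho\in\mq),$$
which are regular with data $(a_P,0,j+kh,a_P^h\psi_{P,l})$. Apply Proposition \ref{prop:limit} to these, for any finite set of large $h$. The terms with $j<j_0$ vanish in the limit, and the others add up to $(-d/ds)^hG^\omega$.

If $F_k+L\in\cD$, then $F\in\cD$, and we can choose this finite set so that the $\partial^hF$ are algebraically dependent over $\mc$. Then $G^\omega$ is differentially algebraic by Lemma \ref{lem:leading}, contradicting Corollary \ref{cor:rank}.
\end{proof}

It remains to treat $k=2$, where the reduced polynomials are the $ax^2$. If $\chi(-n)=(-1)^j\chi(n)$, then $B(ax^2,\chi,j)$ is half of the sum over all $n\in\mz$, up to a constant. Splitting that sum into progressions shows that it lies in the $E$-span $E\cT$ of $\cT$. We call $B(ax^2,\chi,j)$ \emph{false} if instead $\chi(-n)=(-1)^{j+1}\chi(n)$. The duals now have rank one, so we look for dominant terms in a different expansion.

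\begin{lemma}\label{lem:stokes}
Let $B=B(ax^2,\chi,j)$ be false, with $j\ge2$. There is a holomorphic function $H$ on the sector $-5\pi/2<\arg t<\pi/2$ such that $t^jH$ has a Gevrey expansion, and such that for $t>0$, with $H^*(t)=H(e^{-2\pi i}t)$,
$$B=\frac{H+H^*}2,\qquad H^*-H=\sum_{\xi>0}\hat\chi(-\xi)\,p_{a,j}(\xi)\,e^{-\pi^2\xi^2/(at)}.$$
Here $p_{a,j}$ is a polynomial of degree exactly $j$ with coefficients in $\mc[t^{-1/2}]$, independent of $\chi$.
\end{lemma}
\begin{proof}
Let $\Phi(x)=\frac\pi M\sum_{l=1}^M\chi(l)\cot\frac{\pi(x-l)}M$, which has residue $\chi(n)$ at each integer $n$. Put $\Psi_\pm(x)=x^j(\Phi(x)\pm\pi i\hat\chi(0))$. These functions are holomorphic at $0$, and the parity of $\chi$ gives $\Psi_-(-x)=\Psi_+(x)$. In the upper half-plane
\begin{equation}\label{eq:psi}
\Psi_+(x)=-2\pi i\,x^j\sum_{\xi>0}\hat\chi(-\xi)\ee(\xi x).
\end{equation}
Let $m(t)=\hat\chi(0)\int_0^\infty x^je^{-atx^2}dx$. It is zero for even $j$, and a constant multiple of $t^{-(j+1)/2}$ for odd $j$. For $0<\vartheta<\pi$ and $|\arg t+2\vartheta|<\pi/2$ define
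$$H(t)=m(t)-\frac1{\pi i}\int_0^{e^{i\vartheta}\infty}\Psi_+(x)e^{-atx^2}dx.$$
By Cauchy's theorem these definitions agree on overlaps. On each ray $\Psi_+$ decays exponentially. The remainder after $n$ terms of the Taylor series of $e^{-z}$ is at most $|z|^n/n!$ for $\re z\ge0$. So the corresponding remainder of the integral is at most $C^{n+1}|t|^n(2n)!/n!$, which gives the Gevrey expansion.

Let $t>0$ and $\vartheta<\pi/4$. The residue theorem gives
$$B=m(t)+\frac1{2\pi i}\int_0^{e^{-i\vartheta}\infty}\Psi_-(x)e^{-atx^2}dx-\frac1{2\pi i}\int_0^{e^{i\vartheta}\infty}\Psi_+(x)e^{-atx^2}dx.$$
Substituting $-x$ for $x$ moves the first integral to the ray of angle $\pi-\vartheta$, which is the ray that defines $H^*$. This proves the first formula.

The difference $H^*-H$ is $1/(\pi i)$ times the integral of $\Psi_+(x)e^{-atx^2}$ inward along the ray of angle $\pi-\vartheta$ and outward along the ray of angle $\vartheta$. Deform this path to $\mr+i$, insert (\ref{eq:psi}), and move the path to $\mr$ in each term. We get
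$$H^*-H=-2\sum_{\xi>0}\hat\chi(-\xi)\int_\mr x^je^{-atx^2}\ee(\xi x)\,dx.$$
The last integral equals $(2\pi i)^{-j}(d/d\xi)^j\big(\sqrt{\pi/(at)}\,e^{-\pi^2\xi^2/(at)}\big)$, which has the required form.
\end{proof}

\begin{proposition}\label{prop:false}
The false series among the $B(ax^2,\chi_l,j)$, with $ax^2\in\cP$, $1\le l\le M$ and $j\ge0$, are algebraically independent over $\cD$.
\end{proposition}
\begin{proof}
We have $\partial B(ax^2,\chi,j)=aB(ax^2,\chi,j+2)$. By (ii) of Proposition \ref{prop:diff} it suffices to show that the false series with $j\ge2$ are algebraically independent over $\mc$. Suppose that $r$ of them are dependent. Let $H$ be the vector of the corresponding functions from Lemma \ref{lem:stokes}, and let $\widehat H\in\mc((t))^r$ be its expansion. Since $\widehat H$ is also the asymptotic expansion of the $r$ series as $t\to0^+$, its entries are dependent.

Put $K=\mc(t^{1/2})$ and choose $0\ne R\in K[Y_1,\dots,Y_r]$ of least degree with $R(\widehat H)=0$. Clearing denominators and separating integer from half-integer powers of $t$, we may assume that $R$ has coefficients in $\mc[t]$. By (iii) of Proposition \ref{prop:classical}, $R(H)=0$ on the whole sector. Hence $R(H)=R(H^*)=0$ for $t>0$.

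The exponents $\pi^2\xi^2/a$ are integer multiples of some $\lambda_0>0$, and each of them determines $(a,\xi)$. With $X=e^{-\lambda_0/t}$ we thus have $H^*-H=V=\sum_{n\ge1}V_nX^n$, where $V_n\in K^r$. Treating $X$ as a variable, write
$$R(Y+V)=R(Y)+\sum_{n\ge1}R_n(Y)X^n,\qquad R_n\in K[Y],\quad\deg R_n<\deg R.$$
Suppose that some $R_n$ is nonzero, and take the least such $n$. By the choice of $R$ we have $R_n(\widehat H)\ne0$, so $R_n(H)$ is asymptotic to a nonzero multiple of a power of $t$. But as $t\to0^+$,
$$0=R(H^*)-R(H)=R_n(H)X^n+O(t^{-C}X^{n+1})$$
for some $C$, and the first term dominates. This is impossible, so $R(Y+V)=R(Y)$ in $K[[X]][Y]$.

It follows that $R(Y+zV)=R(Y)$ for all positive integers $z$, hence identically in $z$. Differentiate at $z=0$ and compare powers of $X$. This shows that the derivative of $R$ in each direction $V_n$ is zero.

Finally, the $V_n$ span $K^r$. Indeed, suppose that a linear form with coefficients $z_{a,l,j}\in K$ vanishes on all of them. Then for every $a$ and every $\xi>0$,
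$$\sum_j\Big(\sum_lz_{a,l,j}\hat\chi_l(-\xi)\Big)p_{a,j}(\xi)=0.$$
The inner sums are constant on each class $\xi_0+\mz$, and the $p_{a,j}$ have distinct degrees. So all the inner sums vanish. The $\hat\chi_l$ are linearly independent, and therefore every $z_{a,l,j}$ is zero. We conclude that $R$ has degree zero, a contradiction.
\end{proof}

\begin{remark}{\rm
Lemma \ref{lem:stokes} is a form of the known Borel summability of partial theta series; see \cite{HLSS23}. The idea of obtaining derivations from the difference of two Borel sums, which underlies Proposition \ref{prop:false}, is due to J. \'Ecalle \cite{Ec81}.}
\end{remark}

We now combine the three propositions.

\begin{theorem}\label{thm:poly}
$\ $
\begin{itemize}
\item[(i)] If $k\ge3$ and $F_1,\dots,F_r\in\cV_k$ are $\mc(q)$-linearly independent modulo $\mc(q)$, then they are algebraically independent over $\cD$.
\item[(ii)] If $F_1,\dots,F_r\in\cV_2$ are $\mc(q)$-linearly independent modulo $\cT$, then they are algebraically independent over $\cD$.
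\item[(iii)] $(\cV_2+\cV_3+\cdots)\cap\cD=\cT$.
\end{itemize}
\end{theorem}
\begin{proof}
For (i), Lemma \ref{lem:normal} writes each $F_i$ as an element of $E$ plus an $E$-linear form in the series of Proposition \ref{prop:indep}. By linear disjointness the $F_i$ are $E$-linearly independent modulo $E$, so these forms are linearly independent. Linearly independent forms in algebraically independent elements are algebraically independent, and the claim follows as $E\subset\cD$. The proof of (ii) is the same, working modulo $E\cT\subset\cD$ and using Proposition \ref{prop:false}.

For (iii), an element of the intersection lies in $\cV_2$ by Proposition \ref{prop:mixed}, and then in $\cT$ by (ii). The reverse inclusion is (iii) of Proposition \ref{prop:diff}.
\end{proof}

\begin{remark}{\rm
Two questions are not settled here. We do not determine the nonlinear relations between series of different degrees. We also do not know whether Theorem \ref{thm:gap} holds for arbitrary nonzero coefficients $w_n$.}
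\end{remark}

\end{document}
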